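\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=14.5cm,textheight=22cm,hmarginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\calF}{\mathcal F}
\newcommand{\diff}{\mathrm d}
\newcommand{\sm}{\setminus}
\newcommand{\sq}{\square}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Diffusion-limited erosion and the contracting Hele-Shaw flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Random walkers from infinity erode a planar lattice body of size $R$ and of
arbitrary shape. We prove that the largest deviation of the body from the
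contracting Hele-Shaw flow has exact order $\log R$ at every time when the flow
is smooth. We also find the Gaussian limit of the fluctuations, and we show that
the last surviving site obeys a central limit theorem on the scale
$\sqrt{\log R}$.
\end{abstract}

\maketitle

\section{Introduction}

Diffusion-limited erosion is a lattice model for a solid which is dissolved by a
reactant diffusing in from far away. Starting from a finite set
$A_0\subset\Z^2$, we put
\[
   A_n:=A_{n-1}\sm\{X_n\},\qquad n=1,\ldots,|A_0|,
\]
where $X_n$ is the site at which a simple random walk from infinity first meets
$A_{n-1}$. The rule goes back to Paterson \cite{Pat} and to Meakin and Deutch
\cite{MD}. Simulations and a linearized theory \cite{MD,KM} predict that the
eroding surface is only logarithmically rough.

The prediction is a theorem for a cavity which grows around a point source of
walkers, a process known as internal DLA. Its limit shape is a disc \cite{LBG},
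and at radius $R$ the error is $O(\log R)$ by the work of Jerison, Levine and
Sheffield \cite{JLS1}; Asselah and Gaudilli\`ere obtained the upper bound
$O(\log^2R)$ and a lower bound of order $\sqrt{\log R}$ \cite{AG1,AG2}. The
fluctuations converge to a relative of the Gaussian free field \cite{JLS2}, and
flat fronts in a cylinder are treated in \cite{JLS3}. These arguments rely on the
symmetry of the front. For internal DLA with fronts of general shape there is a
shape theorem \cite{LP}, but the best error bound known to us is a power of $R$,
due to Darrow \cite{Dar1}. For a bounded body attacked from the outside we know
of no earlier bound on the roughness, even when the body is a disc.

Here we prove the logarithmic roughness prediction for bodies
$A_0=RD\cap\Z^2$, where $D$ is any bounded Lipschitz domain. The deterministic
counterpart of the process is a contracting Hele-Shaw bubble $K_t$. At every
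time $t$ when the bubble is smooth and lies inside $D$, we show that with high
probability
\[
   c\log R\le
   \max\bigl\{\dist(x,R\,\partial K_t):\
   x\in A_{\lfloor tR^2\rfloor}\,\triangle\,(RK_t\cap\Z^2)\bigr\}
   \le C\log R.
\]
For a smooth Jordan domain this covers almost every $t$, including times after
the body has broken into pieces. The fluctuations converge to the balayage onto
$\partial K_t$ of white noise in the eroded region. Finally, the last site to
survive lies at a Gaussian displacement of order $\sqrt{\log R}$ from the minimum
point of the logarithmic potential of the body. The proofs rest on one
observation. Each site is removed only once, so the quadratic variation of every
linear statistic is controlled in advance, whatever the shape of the front.

Section~\ref{sec:Pre} collects what we need about the potential kernel and the
Hele-Shaw flow. In Section~\ref{sec:Id} we compare the potential of the removed
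sites with its deterministic analogue and estimate the martingales which appear.
Section~\ref{sec:Est} has two auxiliary estimates. The three theorems are stated
and proved in Section~\ref{sec:Main}.

\section{Preliminaries}
\label{sec:Pre}

We identify $\R^2$ with $\C$, write $z\cdot w$ for the real inner product, and
let $B(z,r)$ be the open disc. The symbol $|S|$ means cardinality for lattice
sets and area otherwise, and integrals with no measure indicated are area
integrals. We let $\sq_x$ be the unit square centred at $x\in\Z^2$ and put
$S^\sq:=\bigcup_{x\in S}\sq_x$. For a compactly supported real measure $\nu$ of
total variation $\|\nu\|$, we write
\[
   U^\nu(z):=\frac1{2\pi}\int\log|z-w|\,\diff\nu(w),
\]
and $U^S$ is the potential of area measure on $S$.

The bounded Lipschitz domain $D$ is fixed, $R$ is large, and
\[
   A_0:=RD\cap\Z^2,\qquad N:=|A_0|,\qquad E_n:=A_0\sm A_n,\qquad
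   \calF_n:=\sigma(X_1,\ldots,X_n).
\]
Positive constants $c,C$ may change from line to line. They never depend on $R$.

\subsection{The potential kernel and harmonic measure}
Let $a$ be the potential kernel of simple random walk, multiplied by $1/4$ and
shifted by a constant so that
\[
   a(x)=\frac1{2\pi}\log|x|+O(|x|^{-2}),\qquad x\in\Z^2\sm\{0\};
\]
see \cite[Thm.~4.4.4]{LL}. We extend $a$ to $\C$ by bilinear interpolation in
each lattice cell. The expansion then gives
\begin{equation}\label{eq:eps}
   \varepsilon(z):=a(z)-U^{\sq_0}(z)=O\bigl((1+|z|)^{-2}\bigr)
\end{equation}
and
\begin{equation}\label{eq:taylor}
   a(z+y)-a(z)=\frac{y\cdot z}{2\pi|z|^2}+O\Bigl(\frac{|y|^2}{|z|^2}\Bigr),
   \qquad 1\le|y|\le|z|/2.
\end{equation}
It also shows that the local Lipschitz constant of $a$ at $z$ is
$O(1/(1+|z|))$. For a finite set $S\subset\Z^2$ we have
$\sum_{x\in S}(1+|z-x|)^{-2}\le C\log(2+|S|)$. Integrating along a segment and
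using Minkowski's inequality, we get
\begin{equation}\label{eq:l2}
   \sum_{x\in S}|a(z+y-x)-a(z-x)|^2\le C|y|^2\log(2+|S|),\qquad y,z\in\C.
\end{equation}

Let $\omega_A$ be the harmonic measure from infinity of a finite nonempty set
$A\subset\Z^2$. Given $\calF_{n-1}$, the site $X_n$ has law $\omega_{A_{n-1}}$.
The potential of $\omega_A$ equals a constant $\gamma_A$ on $A$ and is at least
$\gamma_A$ on $\Z^2$ (see \cite[Sec.~6.6]{LL}). By interpolation,
\begin{equation}\label{eq:g}
   g_A(z):=\sum_{x\in A}a(z-x)\,\omega_A(x)-\gamma_A\ge0,\qquad z\in\C.
\end{equation}
We have $g_A(z)=0$ if $z\in A$, and also if $A$ contains every site of $B(z,2)$.
Comparing with a point of $A$, we see that $g_A\le C\log R$ on $RD$ when
$A\subset A_0$.

\subsection{The contracting Hele-Shaw flow}
\label{sec:HS}
We call a time $t\in(0,|D|)$ \emph{regular} if there is a compact set
$K_t\subset D$ such that:
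\begin{enumerate}
\item[(a)] $K_t$ is a finite disjoint union of closed Jordan domains with
$C^\infty$ boundaries, and $|D\sm K_t|=t$.
\item[(b)] For some constant $c_t$, the function $v_t:=U^{D\sm K_t}-c_t$ vanishes
on $K_t$ and is positive in $\C\sm K_t$.
\end{enumerate}
Then $v_t$ and $\nabla v_t$ vanish on $\partial K_t$, while $\Delta v_t=1$ in
$D\sm K_t$. As $v_t$ is smooth up to $\partial K_t$ from the outside, its second
normal derivative there is $1$. Hence
\begin{equation}\label{eq:growth}
   v_t(z)\ge c\dist(z,K_t)^2,\qquad z\in D.
\end{equation}

\begin{rem}\label{rem:generic}
The proofs use only (a) and (b), but it is worth recalling when they hold. For
each $t\in(0,|D|)$, the obstacle problem
\[
   v_t\ge0,\qquad \Delta v_t=1_{D\cap\{v_t>0\}},\qquad
   v_t(z)=\frac t{2\pi}\log|z|+O(1)\quad(z\to\infty)
\]
has a unique solution, which increases continuously with $t$. The sets
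$K_t=\{v_t=0\}$ form the contracting bubble studied by Entov and Etingof
\cite{EE}. If $D$ is an ellipse, they are homothetic ellipses and every time is
regular. If $D$ is a smooth Jordan domain, then $K_t\subset D$ by Hopf's lemma.
Moreover, for $t'>t$ the maximum principle shows that $v_{t'}-v_t$ is at least
$t'-t$ times the Green function of $\C\sm K_t$ with pole at infinity. For such
monotone families in the plane, the free boundary has no singular points for
almost every $t$ (see \cite{FRS}, and \cite{Mon} for the first result of this
kind). So almost every time is then regular.
\end{rem}

When a regular time $t$ has been fixed, we use the notation
\[
   n:=\lfloor tR^2\rfloor,\quad K:=RK_t,\quad F:=RD\sm K,\quad
   v(z):=R^2v_t(z/R),\quad d(z):=\dist(z,\partial K),
\]
and we let $T_\delta$ be the closed $\delta$-neighbourhood of $\partial F$. Note
that $v-U^F$ is constant. We choose $\rho=\rho_0R$, with $\rho_0>0$ fixed, so that
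$\dist(K,\C\sm RD)\ge2\rho$ and $K$ has interior and exterior tangent discs of
radius $\rho$ at each $p\in\partial K$. If $e=e(p)$ is the unit normal pointing
into $K$, then
\begin{equation}\label{eq:flat}
   |(q-p)\cdot e|\le|q-p|^2/(2\rho),\qquad q\in\partial F.
\end{equation}
For $1\le\delta\le\rho$ and $s\ge\delta$ we have $|T_\delta|\le C\delta R$ and
$|T_\delta\cap B(p,s)|\le C\delta s$.

\section{A potential identity and its martingales}
\label{sec:Id}

\subsection{The potential of the removed sites}
For $f:A_0\to\R$ and $0\le k\le N$, we put
\[
   M_k[f]:=\sum_{j=1}^k\bigl(f(X_j)-\Ex[f(X_j)\mid\calF_{j-1}]\bigr),
   \qquad u_k:=\sum_{j=1}^kg_{A_{j-1}}\ge0.
\]
The function $u_k$ vanishes on $A_{k-1}$, and at each point $z$ such that all
sites of $B(z,2)$ lie in $A_{k-1}$. We call a compactly supported real measure
$\nu$ \emph{neutral} if $\nu(\C)=0$, and we associate with it the lattice function
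\begin{equation}\label{eq:fnu}
   f_\nu(x):=\int a(z-x)\,\diff\nu(z)
   =\int_{\sq_x}U^\nu+\int\varepsilon(z-x)\,\diff\nu(z).
\end{equation}
By \eqref{eq:eps}, the last term has norm $O(\|\nu\|)$ in $\ell^2(A_0)$ and norm
$O(\|\nu\|\log R)$ in $\ell^1(A_0)$.

\begin{prop}\label{prop:id}
Let $\nu$ be neutral. Then
$\Ex[f_\nu(X_k)\mid\calF_{k-1}]=\int g_{A_{k-1}}\diff\nu$, and hence
\begin{equation}\label{eq:id1}
   \sum_{x\in E_k}f_\nu(x)=\int u_k\,\diff\nu+M_k[f_\nu],\qquad k\le N.
\end{equation}
If $t$ is regular and $\chi:=1_{E_n^\sq}-1_F$, then $|\int\chi|\le1$ and
\begin{equation}\label{eq:id2}
   \sum_{x\in E_n}f_\nu(x)=\int v\,\diff\nu+\int\chi\,U^\nu+O(\|\nu\|\log R).
\end{equation}
\end{prop}

\begin{proof}
For the first assertion, integrate \eqref{eq:g} against $\nu$; the constant drops
out. Next, $\int\chi=n-tR^2$. Summing \eqref{eq:fnu} over $E_n$ gives
\eqref{eq:id2}, since $\int_FU^\nu=\int U^F\diff\nu=\int v\,\diff\nu$.
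\end{proof}

\begin{rem}
Martingales built from discrete harmonic functions are the main tool of
\cite{JLS1,JLS2}. For walkers from infinity, Dembo and Junge \cite{DJ} use the
same cancellation in their study of external DLA.
\end{rem}

\subsection{Concentration}
The next bound is of Bernstein type. Its usefulness comes from the fact that the
variance parameter is a sum over all of $A_0$, so that no information about the
sets $A_k$ is required.

\begin{lem}\label{le:conc}
If $\sum_{x\in A_0}f(x)^2\le\sigma^2$ and $\max|f|\le b$, then
\[
   \Prob\bigl(|M_k[f]|\ge s\bigr)\le
   2\exp\Bigl(-\frac14\min\Bigl\{\frac{s^2}{\sigma^2},\frac sb\Bigr\}\Bigr),
   \qquad s>0,\ k\le N.
\]
\end{lem}

\begin{proof}
Let $|\theta|\le1/(2b)$. The product
\[
   \prod_{j=1}^k\frac{1+\theta f(X_j)}{1+\theta\,\Ex[f(X_j)\mid\calF_{j-1}]}
\]
has mean $1$. Since $y-y^2\le\log(1+y)\le y$ for $|y|\le1/2$, and since the sites
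$X_j$ are distinct, it is at least $\exp(\theta M_k[f]-\theta^2\sigma^2)$. Now
apply Markov's inequality with $\theta=\pm\min\{s/(2\sigma^2),1/(2b)\}$.
\end{proof}

\section{Basic estimates}
\label{sec:Est}

\subsection{Thin channels}
The walkers are unlikely to reach a site deep inside the body without removing a
fixed proportion of the sites around it. The lemma below is a weak form of the
thin tentacle estimate for internal DLA \cite{JLS1}, and we prove it by the
familiar method of counting walkers in shrinking discs (cf.\ \cite{AG1,DLYY}).

\begin{lem}\label{le:thin}
There is an absolute constant $\beta>0$ such that, if $z\in\Z^2$ and all sites
of $B(z,m)$ lie in $A_0$, then
\[
   \Prob\bigl(\text{for some $k$, $z\in E_k$ and
   $|E_k\cap B(z,m)|\le\beta m^2$}\bigr)\le Ce^{-cm}.
\]
\end{lem}

\begin{proof}
We first find an absolute constant $L\ge4$ with the following property. If
$V\ge1$, $w:=L\sqrt V<s$, and a finite set $A$ contains all but at most $V$ sites
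of $B(z,s)$, then
\begin{equation}\label{eq:onestep}
   \omega_A(B(z,s-w))\le\tfrac1{20}\,\omega_A(B(z,s)).
\end{equation}
Start a walk far away, and let $P$ be the probability that it enters
$B(z,s-w/2)$ no later than it meets $A$. If $y$ is the entrance site, then
$B(y,w/4)\subset B(z,s)\sm B(z,s-w)$. Run the walk for $T:=\lceil LV\rceil$ more
steps. By Doob's inequality it leaves $B(y,w/4)$ with probability at most
$16T/w^2\le32/L$. It ends in $B(z,s)\sm A$ with probability at most
$CV/T\le C/L$. If neither happens, it first meets $A$ inside $B(y,w/4)$. So it
first meets $A$ inside $B(z,s-w)$ with probability at most $CP/L$, and inside
$B(z,s)$ with probability at least $(1-C/L)P$. For large $L$ this gives
\eqref{eq:onestep}.

We may assume that $m\ge4$. Put $\beta:=1/(16L^2)$, $V_j:=4^{-j}\beta m^2$,
$s_0:=m$, $s_{j+1}:=s_j-L\sqrt{V_j}$, and $B_j:=B(z,s_j)$. Then $s_j\ge m/2$ for
all $j$. Let $J$ be the first index with $V_J<m/4$. For $j<J$,
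\eqref{eq:onestep} shows that
\[
   2^{|E_k\cap B_{j+1}|}\,(20/21)^{|E_k\cap B_j|},
\]
stopped when $|E_k\cap B_j|$ first exceeds $V_j$, is a supermartingale in $k$. As
$2^{1/4}\cdot20/21>1.1$, the probability that for some $k$ we have both
$|E_k\cap B_j|\le V_j$ and $|E_k\cap B_{j+1}|>V_{j+1}$ is at most $1.1^{-V_j}$.
The sum over $j<J$ is at most $Ce^{-cm}$.

Outside these events, $|E_k\cap B(z,m)|\le\beta m^2$ implies that
$|E_k\cap B(z,m/2)|<m/4$. Then $z\notin E_k$, because a walker which removes $z$
must arrive along a path of removed sites, and this path has at least $m/2$ sites
in $B(z,m/2)$, counting $z$.
\end{proof}

\subsection{Green functions}
\label{sec:Green}
We fix a regular time. Let $S$ be either $K$ or a closed disc contained in $K$,
and let $\zeta\in RD\sm S$. We write $G_S(\zeta,\cdot)$ for the Green function of
the complement of $S$ in the Riemann sphere, with singularity
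$-\frac1{2\pi}\log|\cdot-\zeta|$, extended by $0$ on $S$. We let $\nu_{S,\zeta}$
be the harmonic measure of that domain at $\zeta$, minus $\delta_\zeta$. This is
a neutral measure, and (see \cite[Sec.~II.4]{ST})
\begin{equation}\label{eq:bal}
   U^{\nu_{S,\zeta}}(w)=G_S(\zeta,w)-G_S(\zeta,\infty),\qquad w\in\C.
\end{equation}
If $S$ is a disc with centre $o$ and radius $r$, then for $w\notin S$,
\begin{equation}\label{eq:disc}
   G_S(\zeta,w)=\frac1{4\pi}\log\Bigl(1+
   \frac{(|\zeta-o|^2-r^2)(|w-o|^2-r^2)}{r^2|\zeta-w|^2}\Bigr).
\end{equation}

\begin{lem}\label{le:green}
Suppose that $S$ contains a closed disc of radius at least $\rho/2$ at distance
$\ell\ge1$ from $\zeta$, and put $\nu:=\nu_{S,\zeta}$. Then
$G_S(\zeta,\infty)\le C\ell/R$, and
$G_S(\zeta,w)\le C\log(1+\ell/|w-\zeta|)$ for $w\in A_0^\sq$. Moreover,
\[
   \sum_{x\in A_0}f_\nu(x)^2\le C\ell^2\log R,\qquad
   \max_{x\in A_0}|f_\nu(x)|\le C\log R.
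\]
\end{lem}

\begin{proof}
The Green function increases if $S$ is replaced by the disc. In \eqref{eq:disc}
we then have $|\zeta-o|^2-r^2\le CR\ell$ and
$|w-o|^2-r^2\le CR(\ell+|w-\zeta|)$, which gives the first two bounds. By
\eqref{eq:bal}, $|U^\nu(w)|\le C\log(1+\ell/|w-\zeta|)$ on $A_0^\sq$. The last two
bounds now follow from \eqref{eq:fnu}.
\end{proof}

Close to $\partial F$ we need a sharper majorant. For $p\in\partial K$ and
$1\le m\le\rho/10$, put
\[
   \Pi_{p,m}(w):=\frac m{(m+|w-p|)^2}+\frac1R.
\]
The area bounds for $T_\delta$, summed over dyadic annuli around $p$, give
\begin{equation}\label{eq:collar}
   \int_{T_\delta}\Pi_{p,m}\le C\delta,\qquad 1\le\delta\le m.
\end{equation}
Let $\zeta=p+2me$ or $\zeta=p+3me$, and let $w\in T_m$. Then $|w-\zeta|\ge m$, so
that $m+|w-p|\le5|w-\zeta|$. Also, $|(w-p)\cdot e|\le C(m+|w-p|^2/R)$ by
\eqref{eq:flat}. Hence
\begin{equation}\label{eq:Pi}
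   \frac{m+|(w-p)\cdot e|+|w-p|^2/R}{|w-\zeta|^2}\le C\,\Pi_{p,m}(w),
   \qquad w\in T_m.
\end{equation}

\section{The eroded body via the Hele-Shaw flow}
\label{sec:Main}

\subsection{The width of the front}
For a regular time $t$, we measure the roughness by
\[
   W_R:=\max\bigl\{d(x):\ x\in A_n\,\triangle\,(K\cap\Z^2)\bigr\},
\]
with $W_R:=0$ if the two sets agree.

\begin{thm}\label{thm:width}
Let $t$ be a regular time.

\smallskip
\textup{(a)} We have $\Prob(z\in A_n)\le C\exp(-c\,d(z)^2/\log R)$ for every site
$z\notin K$, and
\[
   \Ex\,|A_n\,\triangle\,(K\cap\Z^2)|\le CR\sqrt{\log R}.
\]

\textup{(b)} For each $\gamma>0$ there is a constant $C_\gamma$ such that
$\Prob(W_R>C_\gamma\log R)\le R^{-\gamma}$ for all large $R$.

\smallskip
\textup{(c)} There is a constant $c>0$ such that $\Prob(W_R<c\log R)\to0$ as
$R\to\infty$.
\end{thm}

Testing against a Green function, as in (a), goes back to \cite{LBG}. The passage
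from sites which are removed late to sites which are removed early, in (b),
follows the plan of \cite{JLS1}.

\begin{proof}[Proof of \textup{(a)}]
Let $z\in A_0\sm K$ and $\ell:=d(z)$. We may assume that $\ell\ge C_0\sqrt{\log R}$
with $C_0$ large. Take $\nu:=\nu_{K,z}$. Lemma~\ref{le:green} applies, with the
interior tangent disc at a point of $\partial K$ nearest to $z$.

We have $\chi\le0$ on $F$ and $G_K(z,\cdot)=0$ on $K$. By \eqref{eq:bal},
\[
   \int\chi\,U^\nu\le C+\int_{A_0^\sq\sm RD}G_K(z,\cdot).
\]
The last set has area $O(R)$. So the right-hand side is $O(\ell)$ if
$\ell\le\rho$, and it is $O(R\log R)$ in any case.

Suppose that $z\in A_n$. Then $u_n(z)=0$, so $\int u_n\,\diff\nu\ge0$. Also
$\int v\,\diff\nu=-v(z)\le-c\ell^2$ by \eqref{eq:growth}. Comparing \eqref{eq:id1}
with \eqref{eq:id2}, we find that
\[
   M_n[f_\nu]\le-v(z)+\int\chi\,U^\nu+C\log R\le-c\ell^2/2.
\]
By Lemmas~\ref{le:conc} and~\ref{le:green}, this has probability at most
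$2\exp(-c\ell^2/\log R)$. Summation over $z$ gives
$\Ex|A_n\sm K|\le CR\sqrt{\log R}$. Finally, $|E_n|=n$ and $|A_0\sm K|=n+O(R)$, so
\begin{equation}\label{eq:volume}
   |E_n\cap K|=|A_n\sm K|+O(R).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
To each site $z\in K$ whose depth $m:=d(z)$ lies in $[\log R,\rho/10]$ we attach a
measure as follows. Write $z=p+me$ with $p\in\partial K$. Let $S$ be the closed
disc with centre $p+\rho e$ and radius $\rho-4m$, let $\zeta:=p+3me$, and put
$\nu_z:=\nu_{S,\zeta}$. Note that $\dist(\zeta,S)=m$, and that $\nu_z$ is supported
at points of $K$ of depth at least $3m$.

If $C_1$ is large, the following three statements hold together with probability
at least $1-R^{-\gamma}$. Here $\ell:=C_1\log R$.
\begin{enumerate}
\item[(i)] Every site of $A_n$ is within distance $\ell$ of $K$.
\item[(ii)] If $z\in E_n\cap K$ and $d(z)\ge\ell$, then
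$|E_n\cap B(z,d(z))|>\beta d(z)^2$.
\item[(iii)] $|M_n[f_{\nu_z}]|\le\ell\,d(z)$ whenever $\nu_z$ is defined.
\end{enumerate}
Indeed, each follows by a union bound over $O(R^2)$ sites: (i) from part (a),
(ii) from Lemma~\ref{le:thin}, and (iii) from Lemmas~\ref{le:conc}
and~\ref{le:green}.

Assume (i)--(iii). Let $z$ be a site of $E_n\cap K$ of maximal depth $m$, and
suppose that $m\ge\ell+1$. It suffices to show that $m\le C\ell$. By (i), (ii) and
\eqref{eq:volume}, we have $\beta m^2\le CR\ell$, so $\nu_z$ is defined. By the
maximality of $m$, the function $u_n$ vanishes on the support of $\nu_z$, and so
does $v$. Proposition~\ref{prop:id}, \eqref{eq:bal} and (iii) therefore give
\begin{equation}\label{eq:early}
   \int\chi\,G_S(\zeta,\cdot)=M_n[f_{\nu_z}]+O(\log R)\le C\ell m.
\end{equation}
By (i), $F\sm T_{\ell+1}\subset E_n^\sq$. Since also $F\cap B(z,m+1)\subset T_1$,
we have
\[
   \chi\ge1_{E_n^\sq\cap B(z,m+1)}-1_{T_{\ell+1}}.
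\]
For $w\in B(z,m+1)$ we have $\dist(w,S)\ge m$ and $|w-\zeta|\le4m$, so
$G_S(\zeta,w)\ge c$ by \eqref{eq:disc}. On the other hand,
\[
   |w-p-\rho e|^2-(\rho-4m)^2\le|w-p|^2+2\rho|(w-p)\cdot e|+8\rho m,
\]
so \eqref{eq:disc} and \eqref{eq:Pi} give $G_S(\zeta,\cdot)\le Cm\,\Pi_{p,m}$ on
$T_m$. By (ii) and \eqref{eq:collar}, the left-hand side of \eqref{eq:early} is
at least $c\beta m^2-C\ell m$. Hence $m\le C\ell$.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
For $p\in\partial K$, consider the dipoles
\[
   \mu_{p,m}:=\frac1m(\delta_{p+3me}-\delta_{p+2me}).
\]
By \eqref{eq:l2}, the squares of $f_{\mu_{p,m}}$ sum to $O(\log R)$ over $A_0$,
and clearly $|f_{\mu_{p,m}}|\le Cm^{-1}\log R$ there. By \eqref{eq:taylor},
\begin{equation}\label{eq:dipole}
   f_{\mu_{p,m}}(x)=\frac{e\cdot(p-x)}{2\pi|p-x|^2}
   +O\Bigl(\frac m{|p-x|^2}\Bigr),\qquad|x-p|\ge6m.
\end{equation}
As $|w-p-3me|^2-|w-p-2me|^2=5m^2-2m(w-p)\cdot e$, the bound \eqref{eq:Pi} gives
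\begin{equation}\label{eq:dipolePi}
   |U^{\mu_{p,m}}|\le C\,\Pi_{p,m}\qquad\text{on }T_m.
\end{equation}

Put $\mu_p:=\mu_{p,R^{1/4}}-\mu_{p,R^{1/2}}$ and $h_p:=f_{\mu_p}$. Choose a set
$\mathcal P\subset\partial K$ of at least $cR^{1/4}$ points at mutual distances at
least $R^{3/4}$. The leading terms in \eqref{eq:dipole} cancel, so the $\ell^2$
norm of $h_p$ outside $B(p,R^{3/4}/2)$ is $O(R^{-1/4})$. By the Cauchy--Schwarz
inequality, uniformly for distinct $p,q\in\mathcal P$,
\begin{equation}\label{eq:orth}
   \max_{A_0}|h_p|=o(1),\qquad\sum_{A_0}h_p^2\le C\log R,\qquad
   \sum_{A_0}|h_ph_q|=o(1).
\end{equation}

Let $\tau$ be the smaller of $n$ and the first time when a site within distance
$2$ of the support of some $\mu_p$, $p\in\mathcal P$, is removed. By
Proposition~\ref{prop:id}, $\Ex[h_p(X_k)\mid\calF_{k-1}]=0$ on $\{k\le\tau\}$. For
a fixed $\theta>0$, the products
\[
   L_p:=\prod_{k\le\tau}\bigl(1+\theta h_p(X_k)\bigr)
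\]
thus have mean $1$, and so do the products formed with $h_p+h_q$. Since
$(1+x)(1+y)\le(1+x+y)e^{2|xy|}$ for small $x,y$, and since the $X_k$ are distinct,
\[
   \Ex[L_pL_q]\le\exp\Bigl(2\theta^2\sum_{A_0}|h_ph_q|\Bigr).
\]
By \eqref{eq:orth}, this is $1+o(1)$ for $p\ne q$. For $p=q$ it is at most
$R^{1/8}$ if we fix $\theta$ small enough. The average of the $L_p$ then has
variance $o(1)$. Together with (b), this shows that with probability tending to
$1$ we have $W_R\le C\log R$, $\tau=n$, and $L_p\ge1/2$ for some $p\in\mathcal P$.

We work on this event. The sites $x$ with
\[
   e\cdot(p-x)\ge|p-x|/2,\qquad R^{3/10}\le|p-x|\le R^{2/5},
\]
lie in $F$ at distance at least $cR^{3/10}$ from $K$, so they belong to $E_n$. At
these sites $h_p(x)\ge c/|p-x|$, by \eqref{eq:dipole} with $m=R^{1/4}$ and the
uniform bound with $m=R^{1/2}$. Hence $\sum_{E_n}h_p^2\ge c\log R$. Since
$\log(1+y)\le y-y^2/4$ for small $y$, the inequality $L_p\ge1/2$ yields
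\[
   \sum_{E_n}h_p\ge\frac\theta4\sum_{E_n}h_p^2-\frac{\log2}\theta\ge c\log R.
\]
On the other hand, $v$ vanishes on the support of $\mu_p$, and $\chi$ vanishes off
$T_{W_R+1}$. So \eqref{eq:id2}, \eqref{eq:dipolePi} and \eqref{eq:collar} give
$\sum_{E_n}h_p\le C(W_R+1)$. The two bounds prove (c).
\end{proof}

\subsection{Gaussian fluctuations}
We shall use McLeish's theorem \cite{McL} in the following form. Suppose that the
entries of a martingale difference array are bounded by deterministic numbers
tending to $0$, and that the sums of their squares along the rows converge in
probability to a constant $\sigma^2$. Then the row sums converge in law to
$\mathrm N(0,\sigma^2)$. The vector version follows by taking linear combinations.

For a regular time $t$ and a real function $\phi\in C^\infty(\C)$, let $\phi^t$ be
the bounded harmonic function in $\C\sm K_t$ which equals $\phi$ on
$\partial K_t$. We put
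\[
   Y_R(\phi,t):=\frac1R\sum_{x\in A_{\lfloor tR^2\rfloor}}\phi(x/R)
   -R\int_{K_t}\phi-\frac1R\int(1_{A_0^\sq}-1_{RD})\,\phi^t(\cdot/R).
\]
The last term is deterministic and bounded. It accounts for the rounding of the
initial body to the lattice.

\begin{thm}\label{thm:clt}
As $R\to\infty$, the variables $Y_R(\phi,t)$, with $t$ regular, converge in finite
dimensional distributions to centred Gaussian variables $Y(\phi,t)$. For $t\le s$,
\[
   \Ex\bigl[Y(\phi,t)Y(\psi,s)\bigr]
   =\int_{D\sm K_t}\bigl(\phi^t-\phi^t(\infty)\bigr)
   \bigl(\psi^s-\psi^s(\infty)\bigr).
\]
\end{thm}

\begin{proof}
Extend $\phi^t-\phi^t(\infty)$ to a function $\Phi\in C^\infty(\C)$. Its Laplacian
is supported in $K_t$, has integral $0$, and is
$O(\dist(\cdot,\partial K_t))$. Let $\nu$ be the neutral measure with density
$R^{-2}(\Delta\Phi)(\cdot/R)$. Then $\|\nu\|=O(1)$, and $U^\nu=\Phi(\cdot/R)$ by
Liouville's theorem. By \eqref{eq:fnu}, $f_\nu(x)=\Phi(x/R)+o(1)$ uniformly on
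$A_0$.

Consider the event $W_R\le C\log R$, whose probability tends to $1$. On it, the
functions $g_{A_{k-1}}$ with $k\le n$ vanish in $K$ outside a boundary layer of
width $O(\log R)$, whose $|\nu|$-measure is $O(R^{-2}\log^2R)$. Hence
\begin{equation}\label{eq:drift}
   \bigl|\Ex[f_\nu(X_k)\mid\calF_{k-1}]\bigr|\le CR^{-2}\log^3R,\qquad k\le n,
\end{equation}
and Proposition~\ref{prop:id} gives $\int\chi\,U^\nu=M_n[f_\nu]+O(\log^3R)$. Next,
the function
\[
   1_{A_n^\sq}-1_K=(1_{A_0^\sq}-1_{RD})-\chi
\]
is supported within $O(\log R)$ of $\partial K$. There $\phi(\cdot/R)$ differs from
$U^\nu+\phi^t(\infty)$ by $O(R^{-1}\log R)$. Replacing the sum over $A_n$ by the
integral over $A_n^\sq$ costs $O(1)$, and $|\int\chi|\le1$. We conclude that
\[
   Y_R(\phi,t)=-R^{-1}M_n[f_\nu]+O(R^{-1}\log^3R).
\]

The martingale $R^{-1}M_{\min(k,n)}[f_\nu]$ has increments $O(1/R)$. Let $\Psi$
correspond to $(\psi,s)$ as $\Phi$ does to $(\phi,t)$. By \eqref{eq:drift}, the sum
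of the products of the increments of the two martingales is, with probability
tending to $1$,
\[
   R^{-2}\sum_{x\in E_n}\Phi(x/R)\Psi(x/R)+o(1)=\int_{D\sm K_t}\Phi\Psi+o(1).
\]
The sets $A_k$ decrease, so Theorem~\ref{thm:width}(b) implies that
$K_s\subset K_t$. Thus $\Psi=\psi^s-\psi^s(\infty)$ off $K_t$, and McLeish's theorem
completes the proof.
\end{proof}

Take, for example, $D=B(0,1)$, so that $K_t$ is a disc of some radius $r$, and let
$\phi=\cos k\vartheta$ on its boundary. The variance of $Y(\phi,t)$ is then
\[
   \frac{\pi r^2(1-r^{2k-2})}{2(k-1)}\quad(k\ge2),\qquad
   \pi r^2\log\frac1r\quad(k=1).
\]
The Gaussian free field has $1/k$ in place of $1/(k-1)$, and internal DLA has
$1/(k+1)$ (see \cite{JLS2}, and \cite{Dar2} for extended sources). The mode $k=1$
describes a translation of the body. It feels no restoring force, and this
determines where the erosion ends.

\subsection{The last site}
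A Hele-Shaw bubble disappears at a minimum point of the potential of its initial
shape \cite{EE}. The next theorem is the stochastic version of this fact. It does
not require any time to be regular.

\begin{thm}\label{thm:last}
Suppose that the minimum of $U^D$ over the closure of $D$ is attained at a single
point $z_0\in D$, and that the Hessian $H$ of $U^D$ at $z_0$ is nonsingular. Then
the last site $X_N$ satisfies
\[
   \frac{X_N-Rz_0}{\sqrt{\log R}}\longrightarrow
   \mathrm N\Bigl(0,\frac1{4\pi}H^{-2}\Bigr)\qquad\text{in law, as }R\to\infty.
\]
\end{thm}

For a disc or a square, $z_0$ is the centre and $H=I/2$, so the limiting
covariance is $I/\pi$.

\begin{proof}
Let $x_0$ be a site nearest to $Rz_0$. For $y\in\Z^2$, put
\[
   f_y(x):=a(x_0+y-x)-a(x_0-x),\qquad Q(y):=\sum_{x\in A_0}f_y(x).
\]
By \eqref{eq:id1} with $k=N$,
\begin{equation}\label{eq:min}
   Q(y)-M_N[f_y]=u_N(x_0+y)-u_N(x_0).
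\end{equation}
Since $u_N\ge0$ and $u_N(X_N)=0$, the left-hand side is minimized by $Z:=X_N-x_0$.

We first estimate $Q$. Fix $\delta>0$ with $B(z_0,3\delta)\subset D$. The potential
of $1_{A_0^\sq}-1_{RD}$ has gradient $O(1)$ in $B(x_0,\delta R)$. In the same disc,
the sum $\sum_{x\in A_0}\varepsilon(z-x)$ changes by $O(1/R)$ between neighbouring
sites $z$, because all terms cancel except for $O(R)$ boundary terms of size
$O(R^{-2})$. Hence
\[
   Q(y)=U^{RD}(x_0+y)-U^{RD}(x_0)+O(|y|),\qquad|y|<\delta R.
\]
For the remaining $y\in A_0-x_0$, the same holds with error $O(R\log R)$. The
hypothesis on $U^D$ now gives
\begin{equation}\label{eq:Q}
   Q(y)\ge c|y|^2-C|y|\quad(y\in A_0-x_0),\qquad
   Q(y)=\tfrac12\,y\cdot Hy+O(|y|)\quad(|y|\le\sqrt R).
\end{equation}

We have $\max|f_y|\le C|y|$, and $\sum_{A_0}f_y^2\le C|y|^2\log R$ by
\eqref{eq:l2}. The event $Z=y$ implies that $M_N[f_y]\ge Q(y)$. So
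Lemma~\ref{le:conc}, \eqref{eq:Q} and a union bound show that $|Z|\le C_2\log R$
with probability tending to $1$, if $C_2$ is large.

Let $e_1,e_2$ be the coordinate vectors, and put
\[
   \xi:=\bigl(M_N[f_{e_1}],M_N[f_{e_2}]\bigr),\qquad
   r_y:=f_y-y_1f_{e_1}-y_2f_{e_2}.
\]
By Lemma~\ref{le:conc}, $\xi/\sqrt{\log R}$ is tight. We have $\max|r_y|\le C|y|$.
Using \eqref{eq:taylor} for $|x-x_0|\ge2|y|$ and \eqref{eq:l2} for the other sites,
we also get $\sum r_y^2\le C|y|^2\log(2+|y|)$. Apply Lemma~\ref{le:conc} to each of
the $O(\log^2R)$ points with $|y|\le C_2\log R$. With probability tending to $1$,
all of them satisfy $|M_N[r_y]|\le C|y|\log\log R$, and hence
\begin{equation}\label{eq:quad}
   Q(y)-M_N[f_y]=\tfrac12\,y\cdot Hy-y\cdot\xi+O(|y|\log\log R).
\end{equation}
Comparing $y=Z$ with $y=0$, we get $|Z|\le C(|\xi|+\log\log R)$. Comparing $y=Z$
with a site nearest to $H^{-1}\xi$, we then get
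\[
   |Z-H^{-1}\xi|^2\le C(|\xi|+\log\log R)\log\log R.
\]
This is $o(\log R)$ in probability. So it remains to show that $\xi/\sqrt{\log R}$
converges in law to $\mathrm N(0,I/(4\pi))$.

The increments of $M_k[f_{e_i}]$ are $f_{e_i}(X_k)-m_{k,i}$, where
\[
   m_{k,i}:=\Ex[f_{e_i}(X_k)\mid\calF_{k-1}]
   =g_{A_{k-1}}(x_0+e_i)-g_{A_{k-1}}(x_0).
\]
They are bounded. Every site is removed exactly once, so \eqref{eq:taylor} gives
\[
   \sum_{k=1}^Nf_{e_i}(X_k)f_{e_j}(X_k)=\sum_{x\in A_0}f_{e_i}(x)f_{e_j}(x)
   =\frac{\delta_{ij}}{4\pi}\log R+O(1).
\]
By McLeish's theorem and the Cauchy--Schwarz inequality, it suffices to prove that
$\sum_km_{k,i}^2=o(\log R)$ in probability. Since $g_A\ge0$,
\[
   \sum_k|m_{k,i}|\le u_N(x_0)+u_N(x_0+e_i).
\]
By \eqref{eq:min} and \eqref{eq:quad}, applied with $y=Z$ and $y=e_i$, the
right-hand side divided by $\log R$ is tight. Given $\eta\in(0,1)$, we have
$|f_{e_i}|\le\eta$ outside $B_\eta:=B(x_0,C/\eta)$. Therefore
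$|m_{k,i}|\le\eta+C\omega_{A_{k-1}}(B_\eta)$, and
\[
   \sum_km_{k,i}^2\le\eta\sum_k|m_{k,i}|+C\sum_k\omega_{A_{k-1}}(B_\eta).
\]
The last sum has expectation $|A_0\cap B_\eta|\le C\eta^{-2}$. We divide by
$\log R$, and let first $R\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{rem}
(a) Theorem~\ref{thm:width} determines the order of $W_R$, but we have not shown
that $W_R/\log R$ converges.

(b) Theorems~\ref{thm:width} and~\ref{thm:clt} say nothing about the exceptional
times at which the bubble pinches off or loses a component. The growth estimate
\eqref{eq:growth} can fail at such times, and we do not know the width of the
front there.
\end{rem}

\end{document}
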